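\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathbf i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Ga}{\Gamma}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\DefQ}{\mathsf{DefQ}}
\newcommand{\LB}{\mathsf{Lie^1B}}
\newcommand{\sect}[1]{\bigskip\begin{center}\bf #1\end{center}}
\newcommand{\pt}[1]{\par\bigskip\noindent{\bf #1}}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\Proof}{\par\medskip\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\Box$}

\begin{document}
\sloppy
\title{Denominators of universal deformation quantization\\ and Minkowski numbers}
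\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\sect{\S 1. Introduction}

\noindent Kontsevich \cite{Ko1} quantized all Poisson structures on affine spaces by one universal formula, a sum over graphs with real coefficients. Merkulov \cite{Me} interpreted such formulae as morphisms of dg props. His main theorem produces a morphism
$$
\hat Q:\DefQ\longrightarrow[\LB^\circlearrowright]_\infty
$$
over $\Q$, whose source governs star products and whose target governs wheeled Poisson structures. Dolgushev \cite{Do2} later obtained a universal formality morphism over $\Q$, and hence a rational morphism into the smaller prop $\LB_\infty^\circlearrowright$ of ordinary Poisson structures. Both proofs solve one linear system over $\Q$ after another. Neither says which primes have to be inverted, or how often.

We answer this question for all odd primes. The answer is given by the Minkowski numbers
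$$
M_d=\prod_{p\ \rm prime}p^{\lfloor\frac d{p-1}\rfloor+\lfloor\frac d{p(p-1)}\rfloor+\lfloor\frac d{p^2(p-1)}\rfloor+\cdots},
$$
which for $d=1,2,\ldots$ are $2,\ 24,\ 48,\ 5760,\ 11520,\ 2903040,\ldots$ Put
$$
N_d=2^{\lfloor d/2\rfloor}M_d .
$$
Star products are normalized by $f\star g=fg+\frac\hbar2\{f,g\}+\cdots$. Their coefficients are taken with respect to unlabelled graphs, with no symmetry factors pulled out (see \S 2.1).

\pt{Main Theorem.} {\em
{\rm(i)} There is a universal formality morphism over $\Q$ in which the coefficient of every graph with $n\geq1$ aerial and $k$ ground vertices lies in $\frac1{N_d}\Z$, where $d=n+\max(k,1)-2$. It defines a morphism of dg props $\DefQ\to\LB_\infty^\circlearrowright$, and a universal star product whose coefficients at order $\hbar^n$ lie in $\frac1{N_n}\Z$.

{\rm(ii)} In every universal star product over $\Q$, the common denominator of the coefficients at order $\hbar^n$ is divisible by $M_n$.}

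\pt{Corollary.} {\em
{\rm(i)} If $(n+1)!$ is invertible in a commutative ring $R$, then every Poisson structure on $R[x^1,\ldots,x^s]$ has a star product modulo $\hbar^{n+1}$.

{\rm(ii)} For a Poisson structure with coefficients of norm at most $1$ on the Tate algebra $\Q_p\langle x^1,\ldots,x^s\rangle$, the above star product converges to an associative product whenever $v_p(\hbar)>p/(p-1)^2$ if $p$ is odd, and whenever $v_2(\hbar)>5/2$ if $p=2$.}

\bigskip\noindent
Thus a single star product has the smallest possible denominators at all orders and all odd primes at once. We do not determine the optimal power of $2$: the two bounds differ by the factor $2^{\lfloor n/2\rfloor}$.

To our knowledge no bound on the denominators of a rational universal star product was known. There are two close predecessors. Alekseev, Podkopaeva and \v Severa \cite{APS} constructed $p$-adic Drinfeld associators with denominators $M_n$ in degree $n$, and rational ones with somewhat larger denominators. We borrow from them two ideas: to define $p$-adic periods as eigenvectors of a Galois element, and to glue the primes by the Chinese remainder theorem. Banks, Panzer and Pym \cite{BPP} proved that the integrals in the logarithmic formality morphism \cite{Ko2,ARTW} are integer combinations of normalized multiple zeta values of weight at most $d$, with the same $d$ as above. These numbers are not known to be rational, and they must still be divided by orders of automorphism groups to give coefficients. As noted in \cite{BPP}, arithmetic information about an associator does not by itself pass to a formality morphism.

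Our proof attaches a $p$-adic number to each logarithmic Kontsevich integral. A direct estimate of this number would lose in two places. The integral at order $\hbar^n$ has dimension $2n$ rather than $n$, and it has to be divided by a symmetry factor. We avoid both losses by ordering the aerial points by height and integrating out their horizontal coordinates. What remains is an $n$-dimensional integral over an orthant, with no symmetry factor.

We write $\ii=\sqrt{-1}$, and $v_p$ is the $p$-adic valuation. ``Almost all'' means all but finitely many. The symbol $\K$ stands for a field of characteristic zero. We shall use the divisibilities $N_aN_b\mid N_{a+b}$ and $j!\mid N_j$, which are clear from the exponents.

In \S 2 we fix the graph formalism and state the results of Dolgushev that we need. In \S 3 we define $p$-adic volumes of semialgebraic chains and bound their denominators. In \S 4 we apply this to configuration spaces. The Main Theorem and its Corollary are proved in \S 5.

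\sect{\S 2. Formality series}

\noindent{\bf 2.1. Graphs.} A graph of type $(n,k)$ has $n$ aerial vertices and $k$ linearly ordered ground vertices. Its edges are directed and start at aerial vertices. Wheels are allowed. Edges from a vertex to itself are not, nor are two edges with the same source and the same target. The edges are ordered, and an odd reordering changes the sign of the graph. A graph is {\em reduced} if every ground vertex has an incoming edge. A {\em series} is a possibly infinite linear combination of isomorphism classes of non-zero graphs, and ``coefficient'' always refers to this basis. The edgeless graph of type $(0,2)$ is denoted by $\mu$.

View a polyvector field $\gamma$ as a function of coordinates $x^a$ and momenta $\psi_a$. Put $\gamma$ at the aerial vertices of $\Ga$ and functions at the ground vertices. Let each edge act by $\sum_a\partial/\partial\psi_a\otimes\partial/\partial x^a$, multiply, and set $\psi=0$. This defines a polydifferential operator $\Phi_\Ga(\gamma)$. For $\pi=\sum_{a<b}\pi^{ab}\psi_a\psi_b$ the corolla of type $(1,2)$ gives the bracket $\{f,g\}$.

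Series carry the Gerstenhaber bracket $[\ ,\ ]$, given by insertion into ground vertices. They also carry a differential $\delta$, which splits an aerial vertex and comes from the Schouten bracket. Both operations have integer structure constants.

\pt{2.2. Definition.} A {\em formality series} is a series $U=\mu+\sum c_\Ga\Ga$, the sum running over reduced graphs with $2n+k-2$ edges, such that the corolla of type $(1,k)$ has coefficient $1/k!$ and
$$
\delta U+\tfrac12[U,U]=0 .
$$

This is a stable formality quasi-isomorphism in the sense of \cite{Do1}, built from reduced graphs. By \cite[\S 2.8]{Me} it is a morphism from $\DefQ$ to the wheeled prop of polyvector fields. Setting to zero the corollas absent from $\LB_\infty$ gives a morphism $\DefQ\to\LB_\infty^\circlearrowright$. Composing with the inclusion into $[\LB^\circlearrowright]_\infty$ gives a morphism $\hat Q$ as in \cite{Me}.

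A {\em universal star product} is an expression
$$
f\star g=fg+\tfrac\hbar2\{f,g\}+\sum_{n\ge2}\hbar^n\sum_\Ga c_\Ga\,\Phi_\Ga(\pi)(f,g),
$$
with $\Ga$ of type $(n,2)$, which is associative for every polynomial Poisson structure $\pi$. Evaluating a formality series at $\hbar\pi$ produces one.

\pt{2.2.1. Weights.} Write $U=\mu+\sum_{n\geq 1}\frac1{n!}\sum_\Ga w_\Ga\Ga$, where now the aerial vertices are numbered and $w_\Ga$ does not depend on the numbering. Put $w_\mu=1$, and put $w_\Ga=0$ if $\Ga$ has a double edge or the wrong number of edges. The equation in \S 2.2 says that
\begin{equation}\label{rel}
\sum_e\pm\,w_{\Ga/e}+\sum_S\pm\,w_{\Ga/S}\,w_{\Ga_S}=0
\end{equation}
for each $\Ga$ with $2n+k-3$ edges. Here $e$ runs over the edges between aerial vertices that have no opposite edge. The set $S$ consists of some aerial vertices and an interval of ground vertices (or a gap between them), and no edge leaves $S$. The graph $\Ga_S$ is the subgraph on $S$, and $\Ga/S$ is obtained by collapsing $S$ to a ground vertex.

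The terms of (\ref{rel}) correspond to faces of Kontsevich's compactified configuration space $\bar C_{n,k}$, and the signs are those of the boundary orientation; see \cite[\S 6.4]{Ko1} and \cite{AMM}.

\pt{2.3. Symmetries.} Let $\fg(\K)$ be the pro-nilpotent Lie algebra of pairs $\xi=(\alpha,\beta)$ of the following kind. The series $\alpha$ is a degree zero cocycle of the full directed graph complex; its graphs have $r\ge2$ vertices and $2r-2$ edges. The series $\beta$ consists of reduced graphs with $2n+k-1$ edges, which forces $n\geq2$. Put
$$
\xi_{\rm lin}V=\alpha\cdot V+[V,\beta],\qquad \xi\cdot U=\xi_{\rm lin}U+\delta\beta,
$$
where $\alpha\cdot V$ is insertion of $\alpha$ into aerial vertices. The group $\exp\fg(\K)$ acts on formality series by
\begin{equation}\label{exp}
e^\xi U=U+\sum_{j\geq1}\frac1{j!}\,\xi_{\rm lin}^{\,j-1}(\xi\cdot U).
\end{equation}

\pt{2.3.1. Theorem} \cite{Do1,Do2}. {\em A formality series over $\Q$ exists. Over any $\K$, the group $\exp\fg(\K)$ acts transitively on formality series.}

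\medskip\noindent
The cited papers do not require graphs to be reduced, but this makes no difference. For fixed $n$ the reduced graphs form the normalized subcomplex for the differential $[\mu,\ ]$. Their inclusion is therefore a filtered quasi-isomorphism of dg Lie algebras, and so induces a bijection on gauge classes of Maurer--Cartan elements \cite{DR}.

\pt{2.4. Bounded series.} The {\em level} of a graph of type $(n,k)$ is $d=n+\max(k,1)-2$. A series over $\Q_p$ is {\em bounded} if its coefficients of level $d$ lie in $N_d^{-1}\Z_p$ for all $d$.

\pt{2.4.1. Lemma.} {\em If $U$ is a bounded formality series and $\xi\in\fg(\Q_p)$ has coefficients in $\Z_p$, then $e^\xi U$ is bounded.}

\Proof Insertion of $\alpha$ raises the level by $r-1\geq1$. The bracket with a graph of $\beta$ adds at least two aerial vertices and lowers $\max(k,1)$ by at most one, so it also raises the level. All graphs in $\delta\beta$ have positive level. Hence the $j$-th term of (\ref{exp}) has its coefficients of level $d$ in $(j!\,N_{d-j})^{-1}\Z_p$, and $j!\,N_{d-j}$ divides $N_d$. \eop

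\sect{\S 3. Frobenius volumes of semialgebraic chains}

\noindent{\bf 3.1. Chains in tori.} Fix a prime $p$. The cohomology of a variety over $\Q$ is that of its complex points. With $p$-adic coefficients it coincides with \'etale cohomology, so ${\rm Gal}(\bar\Q/\Q)$ acts on it. For each prime $\ell\ne p$ fix a geometric Frobenius element $F=F_\ell$. It acts on $\Z_p(j)$ by $\ell^{-j}$. We use two standard facts.

\begin{itemize}
\item[(W)] If $W$ is a variety over $\Q$ of dimension at most $s$, then for almost all $\ell$ the eigenvalues of $F$ on $H^*(W,\Q_p)$ are algebraic numbers of absolute value at most $\ell^s$ \cite{De}.
\item[(H)] The complement $W$ of a non-empty finite set of hyperplanes in $\PP^s$ has the homotopy type of a finite complex of dimension at most $s$. Its integral cohomology ring is torsion free and is generated by the classes $\frac1{2\pi\ii}d\log(\lambda/\lambda')$, where $\lambda,\lambda'$ are equations of the hyperplanes \cite{Br}. If these are rational, then $F$ acts on $H^j(W,\Z_p)$ by $\ell^j$.
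\end{itemize}

In \S\S 3--4 every statement involving $\ell$ is asserted for almost all $\ell$. The exceptional set depends on the finitely many chains in that statement.

Let $\T^m=(\C^*)^m$. An {\em $m$-chain in $\T^m$} is an integer combination of oriented $m$-dimensional semialgebraic cells, mapped semialgebraically into a compact subset of $\T^m$. All data are to be defined over the real algebraic numbers. Triangulating the closure of the graph of the map, we get a finite singular chain $c$.

The boundary of $c$ is supported on a semialgebraic set of dimension less than $m$. On each piece of this set the $m$ complex coordinates are algebraically dependent over $\bar\Q$. Hence the boundary lies in a hypersurface $Z\subset\T^m$ defined over $\Q$, and $c$ has a class in $H_m(\T^m,Z)$.

On the generator $\omega=\bigwedge_j\frac1{2\pi\ii}d\log g_j$ of $H^m(\T^m,\Z)$ the element $F$ acts by $\ell^m$. By (W), $\ell^m$ is not an eigenvalue on $H^*(Z,\Q_p)$. So $\omega$ has a unique lift $\omega_\ell\in H^m(\T^m,Z;\Q_p)$ with $F\omega_\ell=\ell^m\omega_\ell$. Put
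$$
\vol(c)=\langle\omega_\ell,c\rangle\in\Q_p .
$$
By uniqueness, this number does not change when $Z$ is enlarged.

\pt{3.1.1. Lemma.} {\em The function $\vol$ is additive. It vanishes on boundaries and on chains contained in a hypersurface. It is multiplicative on products, and it changes sign under an odd permutation of the coordinates. The volume of $(S^1)^m$ is $1$.}

\Proof A boundary, or a chain contained in $Z$, has zero class. The external product of two classes $\omega_\ell$ is an eigenvector lifting $\omega$. A permutation of the coordinates takes $\omega_\ell$ to an eigenvector lifting $\pm\omega$. On an absolute cycle $\omega_\ell$ agrees with $\omega$. \eop

\pt{3.2. Fibred chains.} An {\em orthant} is a set
$$
\Delta=\{[t_0:\cdots:t_d]\ :\ t_j\in\zeta_j\R_{>0}\}\subset\PP^d(\C),\qquad \zeta_j\in\{1,\ii\}.
$$
Take further variables $v=(v_1,\ldots,v_r)$ and $m=d+r$ functions
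$$
g_e=\frac{L_e(v)+a_e(t)}{L_e(v)+b_e(t)},
$$
where $L_e\neq0$, $a_e$, $b_e$ are linear forms over $\Q$. Let $\theta(t)\in\R^r$ be a rational linear function of $|t_0|,\ldots,|t_d|$, and put
$$
c=\{(t,v):\ t_j\in\zeta_j\R_{>0},\ v\in\R^r+\ii\theta(t)\}/\R_{>0}\ \cong\ \Delta\times\R^r .
$$
We call $c$ a {\em fibred chain over $\Delta$} if no numerator or denominator vanishes on $c$ and all $|g_e|^{\pm1}$ are bounded on $c$. Then $g=(g_e)$ makes $c$ an $m$-chain in $\T^m$. Let $\Omega(c)$ be the $d$-form on $\Delta$ obtained by integrating the form $g^*\omega$ over the fibres $\R^r$. Its convergence will be seen in \S 3.3(b).

\pt{3.2.1. Theorem.} {\em
{\rm(i)} For a fibred chain $c$ over a $d$-dimensional orthant,
$$
(\ell-1)(\ell^2-1)\cdots(\ell^d-1)\,\vol(c)\in\Z_p .
$$
{\rm(ii)} Let $c_1,\ldots,c_s$ be fibred chains over the same orthant, possibly with different $r$. If $\sum\pm\,\Omega(c_j)=0$, then $\sum\pm\vol(c_j)=0$.}

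\medskip\noindent
The point of (i) is that the bound depends on $d$ and not on $m$. The proof needs two lemmas.

\pt{3.2.2. Lemma.} {\em Let $H_1,\ldots,H_s\subset\C^r$ be affine hyperplanes with real linear parts, and let $P=\R^r+\ii\theta$ be disjoint from them. Then their complement contains a compact integral $r$-cycle $\varphi$ such that $P-\varphi$ bounds a closed, possibly non-compact, semialgebraic chain lying at positive distance from all the $H_j$.}

\Proof We use induction on $r$, the case $r=0$ being trivial. Choose $w\in\R^r$ transverse to all $H_j$. After moving $\theta$ slightly, no plane $P+\ii uw$ with $u\geq0$ meets two non-parallel hyperplanes.

The chain $P+\ii[0,\infty)w$ meets $H_j$, if at all, in a real $(r-1)$-plane $P_j\subset H_j$ of the same kind as $P$. This plane is disjoint from the other hyperplanes. Remove the thin tubes $P_j+\{|\zeta|<\varepsilon\}w$ from the chain. What remains is a homology between $P$ and a signed sum of the cylinders $P_j+\{|\zeta|=\varepsilon\}w$. Apply the induction hypothesis to each $P_j\subset H_j$, and multiply the resulting chains by the circle $\{|\zeta|=\varepsilon\}w$, with $\varepsilon$ small enough. \eop

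\bigskip\noindent
Let $A=\Z_p[[q-1]]$ be the completed group ring of $\Z_p(1)$. Put
$$
I=(q-1),\qquad \hat A=\Q_p[[q-1]],\qquad E=\Q_p((q-1)).
$$
The $p$-power roots of an invertible function $\tau$ define a rank one local system $\cL$ of $A$-modules, with monodromy $q$ around a simple zero of $\tau$. If $\tau$ is defined over $\Q$, then $\cL/I^\nu$ is an \'etale sheaf over $\Q$ with graded pieces $\Z_p(j)$, $0\le j<\nu$. We write $\hat\cL=\cL\otimes_A\hat A$ and $\cL_E=\cL\otimes_AE$. The next lemma is due to Beilinson \cite{Be}.

\pt{3.2.3. Lemma.} {\em Let $\tau$ be a regular function on a complex variety, let $j$ be the inclusion of $\{\tau\neq0\}$, and let $\cK$ be a constructible complex of $\Q_p$-sheaves on $\{\tau\neq0\}$. Then $j_!(\cK\otimes\cL_E)\to Rj_*(\cK\otimes\cL_E)$ is an isomorphism.}

\Proof At a zero of $\tau$ the stalk of the target is, up to shift, the cone of $qT-1$ on $\Psi\otimes E$. Here $\Psi$ is the stalk of the nearby cycles of $\cK$, and $T$ is the monodromy. The cohomology of $\Psi$ is finite-dimensional. On it $\det(qT-1)$ is a polynomial in $q$ with constant term $\pm1$, hence a unit of $E$. \eop

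\pt{3.3. Proof of Theorem 3.2.1.}

\step{(a) The base.} Consider the numerators and denominators of the $g_e$. Each minimal linear dependence among their linear parts in $v$ produces a linear form in $t$. Let $\cA$ be the finite set of non-zero forms so obtained. For part (ii), take the union of these sets over all the chains.

The cone over $\Delta$ is the product of a cone in the real coordinates and a cone in the imaginary ones. Subdivide both into rational simplicial cones on which the real parts, respectively the imaginary parts, of the forms in $\cA$ do not change sign. This cuts $\Delta$ into orthants for new rational coordinates. By additivity we may replace $\Delta$ by one of them.

Now in each $\lambda\in\cA$ the non-zero coefficients of the real coordinates have a common sign, and so do those of the imaginary coordinates. Therefore, with constants uniform on the cone over $\Delta$,
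\begin{equation}\label{comp}
|\lambda(t)|\asymp\sum_{t_j\ \text{occurs in}\ \lambda}|t_j| .
\end{equation}
Add to $\cA$ all the sums $t_J=\sum_{j\in J}t_j$, $\emptyset\ne J\subset\{0,\ldots,d\}$. They also satisfy (\ref{comp}). Let $\cB\subset\PP^d$ be the complement of the hyperplanes in $\cA$. Then $\Delta$ is a closed subset of $\cB$.

Blow up all coordinate subspaces of $\PP^d$ in order of increasing dimension, and remove the strict transforms of the non-coordinate hyperplanes in $\cA$. Call the result $Y$, and let $j:\cB\to Y$ be the inclusion. The complement $D=Y\setminus\cB$ is a normal crossing divisor. It has one component $D_{J'}$ for each proper non-empty set $J'$ of coordinates that tend to zero together.

The closure of $\Delta$ in $Y$ is compact. Indeed, on the region $|t_0|\geq\cdots\geq|t_d|$ the blow-up has bounded coordinates $t_i/t_{i-1}$. The strict transform of $\lambda=0$ has equation $\lambda/t_i=0$, where $t_i$ is the first coordinate occurring in $\lambda$. By (\ref{comp}), $\lambda/t_i$ is bounded away from zero on this part of $\Delta$. The other orderings are treated alike.

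Finally put
$$
\tau=\prod_{J\neq\emptyset}\Big(\frac{t_J}{t_0+\cdots+t_d}\Big)^{(-1)^{|J|+1}} .
$$
Its order along $D_{J'}$ is $\sum_{\emptyset\ne J\subset J'}(-1)^{|J|+1}=1$. So $\tau$ is regular on $Y$ with divisor $D$. Let $\cL$ be the associated local system on $\cB$, and fix a trivialization of it over $\Delta$ that reduces to $1$ modulo $I$.

\step{(b) The fibres.} In affine coordinates $t_0=1$, let $X\subset\cB\times\mathbb A^r$ be the complement of the zeros of all numerators and denominators. Let $\rho:X\to\cB$ be the projection. By the choice of $\cA$, its fibres $X_b$ are complements of arrangements with a constant intersection pattern.

Close the fibres up in $\PP^r$, add the hyperplane at infinity, and blow up all intersections of hyperplanes in order of increasing dimension. We get a smooth projective family $\bar X\subset\cB\times\PP^\nu$ in which $\bar X\setminus X$ is a relative normal crossing divisor. Each $g_e$ extends to a morphism $\bar X\to\PP^1$.

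Let $\hat X$ be the closure of the graph of $g|_X$ in $Y\times\PP^\nu\times\T^m$, with projection $\hat\rho:\hat X\to Y$ and open inclusion $J:X\to\hat X$. The part of $\hat X$ over $\cB$ is $g^{-1}(\T^m)\subset\bar X$, the complement of some boundary components. By Ehresmann's theorem, the family of pairs $(\hat X_b,X_b)$ is topologically locally trivial over $\cB$.

The chain $c$ is closed in $X$ and has compact closure in $\hat X$. The same holds for its fibres $c_b\subset X_b\subset\hat X_b$, so the integrals defining $\Omega(c)$ converge.

Each $g_e$ is a ratio of two parallel affine functions of $v$. Hence $|g_e|^{\pm1}$ is bounded on any set at positive distance from the hyperplanes. By Lemma 3.2.2, for a fixed $b\in\Delta$ the class of $c_b$ in $H_r(\hat X_b,\hat X_b\setminus X_b)$ is therefore the image of a class $\varphi\in H_r(X_b,\Z)$.

By (H), the sheaves $R^i\rho_*\Z$ are constant and vanish for $i>r$. So $\varphi$ defines a morphism $R\rho_*\Z\to\Z[-r]$, which we write as $\int_\varphi$. Again by (H), $R^r\rho_*\Z_p$ is a sum of copies of $\Z_p(-r)$. Hence the maps
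$$
\textstyle\int_\varphi:H^m(X,\cL/I^\nu)\to H^d(\cB,\cL/I^\nu)
$$
satisfy $\int_\varphi\circ\,F=\ell^rF\circ\int_\varphi$. Put
$$
\Omega=\textstyle\int_\varphi g^*\omega\in H^d(\cB,\Z).
$$

This class is represented by the holomorphic form obtained by integrating the form $g^*\omega$ over $\varphi$. That form restricts to $\Omega(c)$ on $\Delta$, because a holomorphic $r$-form on $\hat X_b$ vanishes on $\hat X_b\setminus X_b$. A holomorphic $d$-form on $\cB$ is determined by its restriction to $\Delta$, and $H^d(\cB,\Z)$ is torsion free. So every linear relation among the forms $\Omega(c_j)$ holds among the corresponding classes.

\step{(c) Regularized integration over $\Delta$.} Restriction to $\Delta$ gives a map
$$
H^d(Y,j_!\cL)\to H^d_c(\Delta,\cL)=A .
$$
By Lemma 3.2.3 it induces an $E$-linear functional $\reg:H^d(\cB,\cL_E)\to E$. We claim that
\begin{equation}\label{pole}
(q-1)^d\,\reg\big(H^d(\cB,\cL)\big)\subset A .
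\end{equation}
At a point lying on $s\geq 1$ components of $D$, the stalk of $Rj_*\cL$ is the Koszul complex of the sequence $(q-1,\ldots,q-1)$ of length $s\le d$. This uses that $\tau$ has simple zeros. Hence the cone of $j_!\cL\to Rj_*\cL$ has cohomology sheaves only in degrees $1,\ldots,d$, each killed by $q-1$. Its hypercohomology is then killed by $(q-1)^d$. So $(q-1)^d$ times any class in $H^d(\cB,\cL)$ lifts to $H^d(Y,j_!\cL)$, which proves (\ref{pole}).

\step{(d) Reduction to the base.} Choose the hypersurface $Z$ of \S 3.1 to contain $g(\hat X\setminus X)$. Then $\hat\omega=g^*\omega_\ell$ lies in $H^m(\hat X,J_!\Q_p)$, and $\langle\hat\omega,c\rangle=\vol(c)$.

By (W), $\ell^m$ is not an eigenvalue of $F$ on $H^*(\hat X,J_!\Q_p(i))$ for any $i\geq1$. So $\hat\omega$ lifts uniquely to a class $\tilde\omega\in H^m(\hat X,J_!\hat\cL)$ whose reductions modulo all $I^\nu$ are eigenvectors with eigenvalue $\ell^m$. In the same way $\Omega$ lifts uniquely to $\tilde\Omega\in H^d(\cB,\hat\cL)$ with eigenvalue $\ell^d$. By uniqueness, $\int_\varphi(\tilde\omega|_X)=\tilde\Omega$. We claim that
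\begin{equation}\label{fub}
\langle\tilde\omega,c\rangle=\reg(\tilde\Omega).
\end{equation}

Let $\cK$ be the restriction of $R\hat\rho_*J_!\Q_p$ to $\cB$. Applying Lemma 3.2.3 first on $\hat X$ and then on $Y$, we get
$$
R\hat\rho_*J_!\cL_E\cong Rj_*(\cK\otimes\cL_E)\cong j_!(\cK\otimes\cL_E).
$$
So over $E$ the class $\tilde\omega$ lies in $H^m(Y,j_!(\cK\otimes\cL_E))$, and it restricts to a class in $H^m_c(\Delta,\cK\otimes\cL_E)$. Each side of (\ref{fub}) is obtained from this class by applying a morphism $\cK|_\Delta\to\Q_p[-r]$ and then integrating over $\Delta$. On the left the morphism is integration over the fibres of $c$. On the right it is restriction to $X$ followed by $\int_\varphi$.

The complex $\cK|_\Delta$ is constant, since $\Delta$ is contractible and the family is locally trivial. The two morphisms agree at $b$, by the choice of $\varphi$. Hence they are equal, and (\ref{fub}) follows.

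The left side of (\ref{fub}) lies in $\hat A$ and has constant term $\vol(c)$. The right side depends linearly on $\Omega$. Together with (b), this proves part (ii).

\step{(e) The denominator.} Since $\cB$ has no cohomology above degree $d$, the functor $H^d(\cB,-)$ is right exact on local systems. Lift $\Omega$ to $\Omega'\in H^d(\cB,\cL/I^{d+1})$, and put
$$
P(x)=\prod_{i=1}^d(x-\ell^{d-i}).
$$
By (H), $P(F)$ kills $H^d(\cB,I\hat\cL/I^{d+1})$. Hence $P(F)\Omega'=P(\ell^d)\tilde\Omega$ in $H^d(\cB,\hat\cL/I^{d+1})$. Lifting $P(F)\Omega'$ to $\Omega''\in H^d(\cB,\cL)$, we get
$$
P(\ell^d)\,\tilde\Omega-\Omega''\in I^{d+1}H^d(\cB,\hat\cL).
$$
Apply $(q-1)^d\reg$. By (\ref{pole}) this functional maps $H^d(\cB,\hat\cL)=H^d(\cB,\cL)\otimes_A\hat A$ into $\hat A$, and it maps $\Omega''$ into $A$. With (\ref{fub}) we find
$$
P(\ell^d)\,\vol(c)\,(q-1)^d\in A+I^{d+1}\hat A .
$$
So $P(\ell^d)\vol(c)\in\Z_p$. Up to a power of $\ell$, the number $P(\ell^d)$ is $\prod_{i=1}^d(\ell^i-1)$. This proves part (i). \eop

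\sect{\S 4. $p$-adic weights of graphs}

\noindent{\bf 4.1. Configurations ordered by height.} Let $C_{n,k}$ be the space of $n$ distinct points $u_i+\ii h_i$ in the upper half-plane and $k$ real points $x_1<\cdots<x_k$, modulo real translations and dilations. It has dimension $2n+k-2$. For $n\geq 1$ let $C^<_{n,k}$ be the region $h_1<\cdots<h_n$.

Choose rational numbers $0<\kappa_1<\cdots<\kappa_n<1$ and put
$$
z_i=u_i+\ii\kappa_ih_i,\qquad y_i=\ii h_i .
$$
For the $a$-th ground vertex $v$ put $z_v=u_v=x_a$ and $h_v=\kappa_v=0$. To an edge $i\to v$ we attach the function
$$
g_{iv}=\frac{z_i-z_v}{z_i-y_i-z_v}.
$$
If all $\kappa_i$ were $1/2$, then $d\log g_{iv}$ would be the logarithmic propagator of \cite{Ko2,ARTW}. Taking them distinct moves the contour off the poles $z_i=z_v$.

The numerator and denominator of $g_{iv}$ both have real part $u_i-u_v$. Their imaginary parts are $\kappa_ih_i-\kappa_vh_v$ and $-(1-\kappa_i)h_i-\kappa_vh_v$. For $h_1\le\cdots\le h_n$ both are comparable in absolute value to $\max(h_i,h_v)$. So on this closed region $g_{iv}$ is a continuous $\C^*$-valued function of the ray through $(u_i-u_v,h_i,h_v)$. In particular it extends continuously to the closure $\bar C^<_{n,k}$ of $C^<_{n,k}$ in $\bar C_{n,k}$, and $|g_{iv}|^{\pm1}$ is bounded.

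Let $\Ga$ be a numbered graph of type $(n,k)$ with $2n+k-2$ edges. Its edge functions make $C^<_{n,k}$ a fibred chain. The base coordinates are
$$
t=(y_1,\ y_2-y_1,\ \ldots,\ y_n-y_{n-1},\ x_2-x_1,\ \ldots,\ x_k-x_{k-1}).
$$
The fibre coordinates are $z_i-x_1$ if $k\geq1$, and $z_i-z_n$ with $i<n$ if $k=0$. Thus {\em the dimension of the base equals the level of $\Ga$}. Let $w_\Ga^<$ be the volume of this chain. By Cauchy's theorem the form $\Omega(c)$ does not depend on the $\kappa_i$, and so by Theorem 3.2.1(ii) neither does $w_\Ga^<$. Put
$$
w_\Ga=\sum_{\sigma\in S_n}w^<_{\sigma\Ga},
$$
where $\sigma$ renumbers the aerial vertices. The factor $1/n!$ of \S 2.2.1 then cancels:
\begin{equation}\label{cancel}
\frac1{n!}\sum_\Ga w_\Ga\,\Ga=\sum_\Ga w_\Ga^<\,\Ga .
\end{equation}

\pt{4.2. Proposition.} {\em The weight $w_\Ga$ vanishes if $\Ga$ is not reduced, and equals $1/k!$ if $\Ga$ is the corolla of type $(1,k)$. The weights satisfy each of the identities {\rm(\ref{rel})}.}

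\Proof If a ground vertex has no incoming edge, then the map to the torus factors through a space of smaller dimension, so the volume is zero.

For the corolla take $\kappa_1=1/2$. The chain is then the simplex $0<\arg g_1<\cdots<\arg g_k<2\pi$ in $(S^1)^k$. Its $k!$ permuted copies tile $(S^1)^k$, and by Lemma 3.1.1 they have equal volumes.

Now let $\Ga$ have $2n+k-3$ edges. For $n=0$ the identity is the associativity of $\mu$, so let $n\geq1$. For each numbering of the aerial vertices, the edge functions map $\partial\bar C^<_{n,k}$ to a boundary in the torus, and this has volume zero. We add these equations over all numberings. The boundary has three kinds of pieces.

\step{(a)} {\em Several aerial points collide in the upper half-plane.} The edge functions do not depend on the shape of the colliding cluster, and this shape varies in a space of positive dimension. So the image has smaller dimension and its volume is zero.

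\step{(b)} {\em A cluster $S$ collapses to a point of the real line.} The interior of such a face meets $\bar C_{n,k}^<$ only if the aerial vertices of $S$ are the lowest ones. In that case the intersection is the product of the ordered regions for $\Ga_S$ and $\Ga/S$, up to sets of smaller dimension.

If an edge leaves $S$, its function is identically $1$ and the volume is zero. Otherwise the map to the torus is the product of the maps for $\Ga_S$ and $\Ga/S$. If the numbers of edges do not match the dimensions, then one factor lies in a hypersurface and the volume is again zero. In the remaining case the volume is $\pm w^<_{\Ga/S}w^<_{\Ga_S}$.

Numberings in which $S$ comes first correspond to pairs of numberings of $\Ga_S$ and $\Ga/S$. So these faces contribute exactly the second sum in (\ref{rel}).

\step{(c)} {\em Two aerial vertices $a,b$ with consecutive numbers have equal heights.} Each such wall occurs for two numberings, which differ by the exchange of $a$ and $b$, and it occurs with opposite orientations. The two copies are fibred chains over the same orthant, with the same functions. Their fibres differ only by the exchange of $\kappa_a$ and $\kappa_b$.

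As we move one fibre to the other, the only pole we can cross is $z_a=z_b$. So the sum of the two forms $\Omega$ is the fibre integral of the residue of $g^*\omega$ along $z_a=z_b$. There are three cases.
\begin{itemize}
\item If no edge joins $a$ and $b$, there is no pole.
\item If there are edges in both directions, the residue contains the factor $d\log(g_{ab}/g_{ba})$. This vanishes, because $g_{ab}/g_{ba}=-1$ when $z_a=z_b$ and $y_a=y_b$.
\item If there is a single edge $e$, the residue is, up to sign, the integrand of $\Ga/e$ on its own fibred chain.
\end{itemize}
By Theorem 3.2.1(ii), the two walls together have volume $0$ in the first two cases and $\pm w^<_{\Ga/e}$ in the third. Summing over numberings gives $\pm w_{\Ga/e}$.

It remains to check the sign. In the plane of the variable $z_a-z_b$, the region $h_a>h_b$ contributes the real line, displaced upwards and run from left to right. The region $h_a<h_b$ contributes the real line, displaced downwards and run from right to left. Together they form a clockwise loop around $0$. This is also the orientation of the collision face of $\bar C_{n,k}$, which bounds the complement of a small disc. So the walls contribute exactly the first sum in (\ref{rel}). \eop

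\sect{\S 5. Deformation quantization with bounded denominators}

\noindent{\bf 5.1. Theorem.} {\em There is a formality series over $\Q$ whose coefficients of level $d$ lie in $\frac1{N_d}\Z$ for all $d$.}

\medskip\noindent
By \S 2.2 this is part (i) of the Main Theorem, since a graph of type $(n,2)$ has level $n$.

\Proof We first treat one prime at a time, and then glue.

\step{Step I. A bounded formality series over $\Q_p$.} If $p$ is odd, take primes $\ell$ that generate $(\Z/p^2)^*$. Then $v_p(\ell^j-1)$ equals $1+v_p(j)$ if $p-1$ divides $j$, and $0$ otherwise. If $p=2$, take primes $\ell\equiv3\bmod8$. Then $v_2(\ell^j-1)$ equals $1$ for odd $j$, and $2+v_2(j)$ for even $j$. In both cases
$$
v_p\big((\ell-1)(\ell^2-1)\cdots(\ell^d-1)\big)=v_p(N_d).
$$
By Dirichlet's theorem there are infinitely many such $\ell$.

Fix a finite set of identities (\ref{rel}). They involve finitely many graphs, so for a suitable $\ell$ Proposition 4.2 and Theorem 3.2.1 apply to all of these graphs. By (\ref{cancel}), the coefficient of an unlabelled graph of level $d$ is a signed sum of numbers $w^<_\Ga$ of level $d$. It therefore lies in $N_d^{-1}\Z_p$. So every finite subset of the conditions in \S 2.2 has a bounded solution.

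The space of bounded series is a product of compact sets, and each condition is closed. Hence there is a bounded formality series $U^{(p)}$ over $\Q_p$.

\step{Step II. Passage to $\Q$.} Let $U$ be a formality series over $\Q$, which exists by Theorem 2.3.1. Suppose that $U$ and all the $U^{(p)}$ agree on graphs with fewer than $m$ edges. This holds for $m=1$. We modify all these series so that they also agree on graphs with $m$ edges. The modification will keep the lower terms fixed and keep each $U^{(p)}$ bounded.

Let $\mathfrak s\subset\fg$ consist of those $\xi$ for which $\xi\cdot U$ has no terms with fewer than $m$ edges. For such $\xi$ let $\phi(\xi)$ be the $m$-edge part of $\xi\cdot U$. The operator $\xi_{\rm lin}$ raises the number of edges. Hence $\mathfrak s$ and $\phi$ are defined over $\Q$, and they do not change if $U$ is replaced by $U^{(p)}$. Moreover, by (\ref{exp}), $e^\xi$ fixes the terms with fewer than $m$ edges if and only if $\xi\in\mathfrak s$. In that case it adds $\phi(\xi)$ to the $m$-edge part.

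Put $T=\phi(\mathfrak s(\Q))$, a finite-dimensional vector space. The images of the elements of $\mathfrak s$ with integer coefficients form a lattice $\Lambda\subset T$ of full rank. Let $\eta_p$ be the $m$-edge part of $U^{(p)}-U$. By the transitivity in Theorem 2.3.1, $\eta_p\in T\otimes\Q_p$. For almost all $p$ the vector $\eta_p$ is $p$-integral, and so for almost all $p$ it lies in $\Lambda\otimes\Z_p$.

By the Chinese remainder theorem there is an $\eta\in T$ such that $\eta-\eta_p\in\Lambda\otimes\Z_p$ for every $p$. Choose $\xi\in\mathfrak s(\Q)$ with $\phi(\xi)=\eta$. For each $p$ choose $\xi_p\in\mathfrak s(\Q_p)$ with coefficients in $\Z_p$ and $\phi(\xi_p)=\eta-\eta_p$. Replace $U$ by $e^\xi U$ and $U^{(p)}$ by $e^{\xi_p}U^{(p)}$. The new series agree on graphs with at most $m$ edges, and each $U^{(p)}$ is still bounded by Lemma 2.4.1.

As $m\to\infty$, the coefficients of $U$ stabilize. The limit is a formality series over $\Q$ that is bounded at every prime. \eop

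\pt{5.2. Theorem.} {\em Let $\star$ be a universal star product over $\Q$ whose coefficients at order $\hbar^n$ lie in $\frac1N\Z$. Then $M_n$ divides $N$.}

\Proof Let $\mathfrak n$ be the nilpotent Lie algebra with basis $X,Y_0,\ldots,Y_n$ whose only non-zero brackets are $[X,Y_j]=Y_{j+1}$ for $j<n$. Let $\pi$ be the linear Poisson structure on $\mathfrak n^*$.

A graph gives zero if some aerial vertex has two incoming edges, because $\pi$ is linear. If no vertex does but the graph has a wheel, then its operator contains the trace of a product of adjoint operators, and again gives zero. So only forests of binary trees with leaves at the ground vertices contribute. For such a forest and $V,W\in\mathfrak n$,
\begin{equation}\label{forest}
\Phi_\Ga(\pi)(e^V,e^W)=\pm\,e^{V+W}\prod_{\rm trees}(\text{a Lie monomial in }V,W).
\end{equation}
Here exponentials are formal series in auxiliary parameters scaling $V$ and $W$.

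Taking $V$ and $W$ proportional shows that the $\star$-powers of any $V\in\mathfrak n$ are its ordinary powers. A forest with two or more aerial vertices has at least three leaves, so $V\star W-W\star V=\hbar[V,W]$. The Campbell--Hausdorff formula therefore applies to $e^X\star e^{Y_0}$. Since the $Y_j$ commute, it gives
$$
e^X\star e^{Y_0}=e^{X+Y_0}\exp\Big(\sum_{j=1}^n\frac{B_j}{j!}\,\hbar^jY_j\Big),
\qquad\frac x{1-e^{-x}}=\sum_{j\ge0}\frac{B_j}{j!}x^j .
$$
By (\ref{forest}), the coefficient of $\hbar^n$ in the last exponential lies in $\frac1N\Z[Y_1,\ldots,Y_n]$.

The monomial $Y_1^n$ has coefficient $1/(2^nn!)$, whose $2$-adic valuation is $-v_2(M_n)$. For odd $p$ write $n=a(p-1)+b$ with $0\le b<p-1$. The monomial $Y_{p-1}^aY_1^b$ has coefficient
$$
\frac1{a!}\Big(\frac{B_{p-1}}{(p-1)!}\Big)^a\frac1{2^b\,b!}.
$$
By the von Staudt--Clausen theorem $v_p(B_{p-1})=-1$. So this coefficient has valuation $-a-v_p(a!)=-v_p(M_n)$. \eop

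\medskip\noindent This is part (ii) of the Main Theorem.

\pt{5.3. Proof of the Corollary.} Only primes $p\le n+1$ divide $N_n$. So up to order $\hbar^n$ the star product of Theorem 5.1 is defined over $\Z[1/(n+1)!]$. Its associativity is an identity between graphs with coefficients in that ring, and therefore holds over $R$. This proves (i).

For (ii), each operator $\Phi_\Ga(\pi)$ has norm at most $1$ for the Gauss norm. Moreover $v_p(N_n)\le np/(p-1)^2$ for odd $p$, and $v_2(N_n)\le5n/2$. So the terms of the series tend to zero in norm, and associativity passes to the sum. \eop

\pt{5.4. Remark.} Theorem 5.2 concerns universal formulae. It does not say that any individual Poisson structure in characteristic $p$ fails to have a quantization.

\pt{5.5. Remark.} The factor $2^{\lfloor n/2\rfloor}$ cannot be removed by a better choice of $\ell$ in Step I, since $v_2\big(\prod_{j\le n}(\ell^j-1)\big)\geq v_2(N_n)$ for every odd $\ell$. We expect that $M_n$ is the true answer at the prime $2$ as well, but we have not proved this. Some evidence comes from \cite[Table 1]{BPP}: for $n\le6$, the rational generator listed there for the lattice containing the logarithmic integrals of order $n$ is exactly $1/M_n$.

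\end{document}
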